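# On nonlinear gravitational relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping, for all time, for the radial gravitational Vlasov–Poisson system with a central point mass and a fixed modulus of angular momentum, and more generally for the Vlasov–Poisson system in a one-dimensional potential well. All particles move on bound orbits. For small Gevrey data that are constant near the bottom of the well, the force converges at the rate $t^{-3/2+\delta}$, the distribution function scatters, and the solution tends weakly to a steady state. In particular, small steady shells with a flat core are asymptotically stable. The proof uses a scaling vector field that follows the unknown final frequencies, and a bilinear estimate that separates echoes from the caustics at the turning points.

## 1. Introduction

A slightly disturbed galaxy is expected to settle into a nearby equilibrium, although its equations of motion contain no dissipation [LB]. Hadžić and Schrecker [HS] confirmed this, with rates, for the linearised radial dynamics of small shells around a point mass. For the nonlinear problem with bound orbits, the available results stop at times of order $1/\varepsilon$, where $\varepsilon$ is the size of the perturbation. This is when echoes become important. In this paper we reach $t=\infty$ for systems with one degree of freedom.

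We study the system
$$\partial_tf+w\partial_xf-U_x\partial_wf=0,\qquad U=\Psi+\Phi,\tag{1.1}$$
$$\Phi(t,x)=\int_{x_-}^xk\,m\,dx',\qquad m(t,x)=\iint_{x'<x}f\,dw\,dx'-\beta\iint f\,dw\,dx'.\tag{1.2}$$
Here $\Psi$ and $k$ are real analytic near an interval $[x_-,x_+]$, and $\beta\in\{0,\frac12\}$. There are two main examples.

- **Point mass.** Take $x=r$, $\Psi=-\frac Mr+\frac L{2r^2}$, $k=4\pi^2/r^2$ and $\beta=0$. This is the three-dimensional radial system with a point mass $M$, in which all stars have squared angular momentum $L>0$. Its linearisation was studied in [HRSS].
- **Plane symmetry.** Take $k=4\pi$ and $\beta=\frac12$. This describes a self-gravitating layer in an external well, such as the vertical motion in a galactic disc.

The sign of $k$ plays no role, so confined plasmas are also covered.

### 1.1. Steady states

We assume that $\Psi'<0$ on $[x_-,x_c)$ and $\Psi'>0$ on $(x_c,x_+]$. Let $2\pi P_0(E)$ be the period of the orbit of energy $E$ in the well $\Psi$. Fix a compact interval
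$$I_0\subset(\Psi(x_c),\min\Psi(x_\pm))\quad\text{on which}\quad P_0'\ne0.$$
For the point mass, $P_0=M(-2E)^{-3/2}$, so any compact interval of energies of bound, non-circular orbits will do.

Let $s=101/100$. We write $f_0\in\mathcal G(\varepsilon,r_0)$ if $f_0$ equals a constant $c_0$ where $\frac{w^2}2+\Psi\le\min I_0$, vanishes outside $\{\frac{w^2}2+\Psi<\max I_0\}$, and satisfies
$$|\partial^\alpha f_0|\le\varepsilon r_0^{-|\alpha|}|\alpha|!^s\quad\text{for all }\alpha.$$

Let $F$ be Gevrey of index $s$, with $F'$ supported in the interior of $I_0$ and $F=0$ above $I_0$. If $\beta=0$, the ansatz $\bar f=\eta F(\frac{w^2}2+U)$ turns (1.2) into an initial value problem for an ODE. For small $\eta$ it gives a compactly supported steady state in $\mathcal G(C\eta,r_0)$, for some $r_0>0$. This family includes states with $F'\le0$, which is Antonov's condition.

### 1.2. Main result

**Theorem 1.1.** *Let $\delta\in(0,\frac12)$, $r_0>0$ and $n_*\in\mathbb N$. There are $\varepsilon_0,C>0$ such that, for $\varepsilon\le\varepsilon_0$ and $f_0\in\mathcal G(\varepsilon,r_0)$, the solution of (1.1)–(1.2) is global and the following hold.*

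*(i) There is a potential $U_\infty$ such that, uniformly in $x\in[x_-,x_+]$,*
$$|U_t|\le C\varepsilon\langle t\rangle^{-\frac52+\delta},\quad|U-U_\infty|\le C\varepsilon\langle t\rangle^{-2+\delta},\quad|U_x-U_\infty'|\le C\varepsilon\langle t\rangle^{-\frac32+\delta}.$$

*(ii) Let $E_\infty$, $\theta_\infty$ and $\omega_\infty$ be the energy, angle and frequency in the well $U_\infty$. There is a profile $g_\infty\in C^{n_*}$, constant at low energies, such that*
$$\big|f(t,x,w)-g_\infty\big(\theta_\infty-t\omega_\infty(E_\infty),E_\infty\big)\big|\le C\varepsilon\langle t\rangle^{-1+\delta}.$$

*(iii) The function $f(t)$ converges weakly to the angular mean $F_\infty(E_\infty)$ of $g_\infty$, which is a steady state with potential $U_\infty$.*

The proof is completed in Section 8. No orthogonality condition is imposed, since the final state is part of the solution.

**Corollary 1.2.** *For small $\eta$, the steady states of Section 1.1 are nonlinearly asymptotically stable: every datum $\bar f+f_1$ with $f_1\in\mathcal G(\varepsilon,r_0)$ and $\varepsilon$ small relaxes, as in Theorem 1.1, to a nearby steady state.*

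**Remark 1.3.** The exponent $3/2$ is the one that stationary phase at the turning points gives for pure transport. The field therefore decays only algebraically, however smooth the data are.

**Remark 1.4.** We do not treat data that vary near the elliptic point, large steady states, or a continuum of angular momenta as in [HS]. Our construction uses that a turning point determines the frequency of its orbit, which fails when $L$ varies. The value of $s$ is not optimised.

Nonlinear Landau damping near homogeneous states was proved by Mouhot and Villani [MV]; see also [BMM, GNR]. Bedrossian [B] showed that echoes obstruct a direct extension to Sobolev data. For trapped particles, linear results are given in [CL1, FHR, HRSS, HS]. Nonlinear dynamics on unbound orbits near a point mass are studied in [KW].

The closest works are those of Chaturvedi and Luk [CL2] for the Kepler potential, Eo [E] near Schwarzschild, and Faou, Rousset and Seetohul [FRS] for the HMF model. They work in finite regularity and reach the time $1/\varepsilon$, up to logarithms. The first two allow a range of angular momenta and avoid circular orbits. The third uses the same flat-core assumption as we do. Its authors point out that the nonlinearity loses its convolution structure in action-angle variables, so that it is unclear whether more regularity helps. Theorem 1.1 shows that it does for the Poisson interaction.

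Several ideas come from earlier work. Trading Gevrey radius against echoes, and estimating the field through its own Volterra equation, come from [MV, BMM, GNR]. Adapting the coordinates to the final frequency comes from [BM, CL2]. Our support assumption parallels that of [IJ, MZ] for shear flows.

### 1.3. Strategy of the proof

*The scaling field.* An echo changes both the time $t$ and the temporal frequency of the field, but nearly preserves their product. The associated symmetry is $S=t\partial_t-\omega\partial_\omega$. We choose the angle so that $S$ also acts on functions of $(t,x)$. We then propagate Gevrey regularity in $S$ and $\partial_t$, with $S$ about twice as expensive as $\partial_t$.

*Coordinates that follow the potential.* The factor $t$ produced by phase mixing makes a force of size $t^{-3/2}$ non-integrable. We therefore use the instantaneous energy as a coordinate, so that only $U_t$ multiplies this factor. The energy is relabelled slowly in time, using the past of the solution, to keep $S$ adapted to the true frequencies.

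*Three ranges of derivatives.* We allow the Gevrey radius to shrink like $t^{-\kappa}$. Then $d$ derivatives have a memory of length about $t/d$. For $d\ge t^{1+\theta}$ a direct estimate suffices. For $d\le t^\theta$ we can afford to lose derivatives, and we use decay. In between, we show that an echo either is weak or has a frequency too high to be seen at order $d$.

**Plan of the paper.** Section 2 sets up the coordinates and the bootstrap. Section 3 treats very high derivatives, Section 4 the decay of the field, and Section 5 low derivatives. Section 6 contains estimates for the free flow, which are applied to intermediate derivatives in Section 7. Section 8 concludes.

## 2. Adapted coordinates and the bootstrap

Put $\sigma=s-1=1/100$. All cut-off functions are Gevrey of index $s$. We choose constants in the order
$$C_0,\ \theta,\ J,\ N,\ \kappa,\ \rho_1,\ \rho,\ T_0,\ \varepsilon_1,$$
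with $C_0,J,N,T_0$ large, the others small, and $1/\kappa\in\mathbb N$. A constant $C$ in an exponent depends at most on $C_0$. Constants implicit in $\lesssim$ may depend on everything up to $\rho$, but not on $T_0$ or $\varepsilon_1$.

We pose the data at $t=T_0$ and set $\varepsilon_1=C_1\varepsilon$, with $C_1$ large depending on $T_0$. By the standard local theory, up to time $T_1=T_0^3$ any fixed number of derivatives is bounded by $C(T_0)\varepsilon$. So every estimate below that involves at most $T^2$ derivatives holds with room to spare at times $T\le T_1$. We prove such estimates only for $T\ge T_1$.

### 2.1. The scaling field

Choose intervals $I_0\Subset I_1\Subset\dots\Subset I_4$ with the same properties as $I_0$. On a model plane $(z,v)$ let
$$H=\tfrac12v^2+\Psi(z),\qquad\mathbb A=\{H\in I_3\},\qquad p=\log P_0(H),\qquad\lambda(H)=1/p'(H).$$
Let $\chi$ equal $1$ near $I_3$ and be supported in $I_4$. Define
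$$\alpha(z)=\frac{(\chi\lambda)(\Psi(z))}{\Psi'(z)},\qquad V=\alpha\partial_z+\frac{\lambda(H)-\alpha\Psi'}v\partial_v.$$
Near $v=0$ the numerator is $\lambda(H)-\lambda(\Psi)$. So $V$ is Gevrey on $\mathbb A$, and $Vp=1$.

Choose an angle $\vartheta\in\mathbb R/2\pi\mathbb Z$ that increases along the orbits of $H$ and is constant along $V$. In the coordinates $(\vartheta,p)$,
$$V=\partial_p,\qquad z=Q(\vartheta,p),\qquad Q_p=\alpha(Q).$$
The zeros of $Q_\vartheta$ are the turning points. They are simple, and $\alpha\neq0$ near them. We write $\oint$ for the mean over $\vartheta$.

Our vector fields are
$$S=t\partial_t+\partial_p,\qquad Z^a=S^{a_1}\partial_t^{a_2},\qquad d=|a|.$$
On functions of $(t,z)$, the field $S$ acts as $t\partial_t+\alpha\partial_z$. The operators $Z^a$ commute with $\partial_\vartheta$, $\partial_p$ and $\mathcal D=e^p\partial_t$. For $q$ compactly supported in $p$, they also commute with
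$$I[q](t,z)=\int_{Q<z}q\,d\vartheta\,dp.$$

### 2.2. Coordinates that follow the potential

Let $\mathcal U(t,H)=H+\gamma(t,H)$, where the small *gauge* $\gamma$ is defined in Section 2.3. Let $b_0(z)$ equal $1$ near $x_c$ and be supported in $\{\Psi<\min I_4\}$. Put $a_0=-(1-b_0)/\Psi'$. We define $u(t,z)$, $x(t,z)$ and $w(t,z,v)$ by
$$x=z+a_0u,\qquad U(t,x)=\mathcal U(t,\Psi(z))+b_0u,\qquad w=v\Big(\mathcal U[H,\Psi(z)]-\frac{2b_0u}{v^2}\Big)^{1/2},\tag{2.1}$$
where $\mathcal U[\cdot,\cdot]$ is the divided difference. The implicit function theorem applies because $a_0\Psi'-b_0=-1$. Also $v\ne0$ on $\mathbb A\cap\operatorname{supp}b_0$. By construction, $E:=\frac12w^2+U=\mathcal U(t,H)$.

From now on $f$ is a function of $(t,\vartheta,p)$, and $m$, $\varphi=\Phi(t,x)$ and $\nu=U_t(t,x)$ are functions of $(t,z)$. Put
$$\mathbf u=(\varphi,\varphi_z,\varphi_t).$$
Let $\mathbf g$ list $\gamma(t,H)$, $\gamma(t,\Psi(z))$, $\gamma[H,\Psi(z)]$ and their derivatives up to third order.

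A function is *admissible* if it is analytic in $(\mathbf u,\mathbf g)$ near the origin, with values in the Gevrey functions of $(\vartheta,p)$ or of $z$. By (2.1), $x$ and $w$ are admissible and depend on $\mathbf u$ only through $\varphi$. Differentiating $\varphi=\Phi(t,x)$ gives
$$\varphi_z=mG_0,\qquad\varphi_t=G_1\nu+G_2\gamma_t(t,\Psi),\tag{2.2}$$
with $G_i$ analytic in $(\varphi,m,\mathbf g)$ and $G_1$ close to $1$.

The characteristics of (1.1) span the kernel of the closed form $dw\wedge dx-dE\wedge dt$. Let $\mathcal V=(\mathcal V^t,\mathcal V^\vartheta,\mathcal V^p)$ be the associated divergence-free field, normalised by $\mathcal V^td\vartheta\,dp=dx\,dw$. Its components are admissible, and (1.1) becomes
$$\partial_\vartheta f+A\partial_tf+B\partial_pf=0,\qquad A=\frac{\mathcal V^t}{\mathcal V^\vartheta}>0,\quad B=\frac{\mathcal V^p}{\mathcal V^\vartheta}.\tag{2.3}$$
Since $\dot E=U_t$ along characteristics,
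$$\dot p=\frac BA=\frac{p'(H)}{\mathcal U_H}\big(\nu-\gamma_t(t,H)\big).\tag{2.4}$$

Let $\chi_0(p)$ equal $1$ at energies below $I_1$ and $0$ above $I_1$. For a weight $\Theta(x,w)$, an integration by parts in $w$ gives
$$\iint_{x'<x}f\Theta=I\big[\big((f-c_0\chi_0)\Theta+c_0\Theta^\sharp\big)\mathcal V^t\big],\qquad\Theta^\sharp=-\chi_0'\,\partial_wp\int_0^w\Theta\,dw'.\tag{2.5}$$
So the flat core causes no difficulty. We obtain $m$ from $\Theta=1$, up to a constant, and $\nu$ from $\Theta=-kw$.

### 2.3. The gauge

Fix $\chi_1$ supported in $[\frac14,\frac12]$ with integral one, and put $\langle q\rangle_T=\int q(rT)\chi_1(r)\,dr$. Let $2\pi P(t,E)$ be the period in the potential $U(t,\cdot)$, and let $P^{\rm av}(t,E)=\langle P(\cdot,E)\rangle_t$.

Put $N_*=N+8/\kappa$. Let $\chi_2$ have compact support, integral one, and vanishing moments of orders $1,\dots,N_*$. Write $\chi_{2,t}=t^\kappa\chi_2(t^\kappa\cdot)$ and define
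$$P^\flat=P_0+\chi_3(t/T_0)\,(P^{\rm av}-P_0)*\chi_{2,t},\qquad\gamma=\chi_4(H)\big((P^\flat)^{-1}(P_0(H))-H\big).$$
Here $\chi_3=0$ below $4$ and $\chi_3=1$ above $8$, while $\chi_4=1$ on $I_2$ and is supported in the interior of $I_3$. Thus $\gamma$ depends only on the past of the solution, and
$$P^\flat(t,\mathcal U(t,H))=e^p\quad\text{for }H\in I_2.\tag{2.6}$$

We *freeze* the unknowns at time $T$ as follows. Put $\bar\varphi=\langle\varphi\rangle_T$ and $\bar{\mathbf u}_T=(\bar\varphi,\bar\varphi_z,0)$. Let $\bar{\mathbf g}_T$ be $\mathbf g(T)$ with its time derivatives set to zero. For admissible $G$, put $\bar G=G(\bar{\mathbf u}_T,\bar{\mathbf g}_T)$. Then
$$\bar{\mathcal V}=\jmath(p)(\partial_\vartheta+\bar A\partial_t),\qquad\jmath=|\bar E_p|,\qquad\bar P:=\oint\bar A.$$

### 2.4. Norms

Define
$$M_a(t)=\rho^{-d}\,d!^s\,t^{\kappa(d-N)_+}\mu^{a_1},\qquad\mu=\min\{d+1,t^{1+\theta}\}^s,$$
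$$\|q\|_{t,D}=\max_{|a|\le D}\frac{\sup|Z^aq(t)|}{M_a(t)}.$$
For $d>N$, one more $\partial_t$ multiplies $M_a$ by about $\Lambda=t^\kappa d^s$, and one more $S$ multiplies it by about $\Sigma=\Lambda\mu$. We have
$$\sum_{|j|=i}\binom ajM_jM_{a-j}\le\binom di^{-\sigma}M_a.\tag{2.7}$$
This has three consequences.

- The norms are algebra norms, with constants independent of $t$ and $D$.
- In Leibniz' rule, the terms with $J<|j|<d-J$ contribute $\lesssim d^{-\sigma J}M_a$.
- For $|j|\le J$ we have $\binom ajM_{a-j}\lesssim M_a$.

For small $\rho$, fixed Gevrey functions have norm $\lesssim1$, even with $4\rho$ in place of $\rho$. The same estimates control the commutators $\partial_tS^n=(S+1)^n\partial_t$ and $\partial_zS^n=(S+\alpha')^n\partial_z$. Hence $I$, $\partial_zI$ and $\int_{x_-}^z$ are bounded in these norms.

Moving $t\partial_t$ onto $\chi_1$ shows that $\langle\cdot\rangle_T$ is bounded as well, with the smaller weights $M_a(T/2)$.

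At $t=T_0$, differentiating (1.1) bounds all space-time derivatives of $f$ of order $d$ by $\varepsilon K^{d+1}d!^s$, with $K$ independent of $T_0$. This is the usual majorant argument. The Gevrey implicit function theorem transfers the bound to our coordinates. Each $S$ costs a further factor $T_0$, and $\mu\ge T_0$ when $d\ge T_0$. Thus
$$|Z^af(T_0)|\le\tfrac14\varepsilon_1M_a(T_0).\tag{2.8}$$

### 2.5. The bootstrap

Fix a large time $T_*$. Let $T\le T_*$, and assume the following for $t\le T$.

- **(B1)** $\|f\|_{t,T_*^2}\le\varepsilon_1$, and $f$ is locally constant outside $\{H\in I_1\}$.
- **(B2)** For $t\ge8T_0$, $d\le t^{2\theta}$ and $t'\in[t/8,t]$,
$$|Z^a(\mathbf u-\bar{\mathbf u}_t)(t')|+t|Z^a\varphi_t(t')|\le\varepsilon_1((d+1)t^\kappa)^{C_0}t^{-3/2}M_a(t).$$
- **(B3)** For all $n,i\ge0$,
$$|\partial_H^n(t\partial_t)^i\gamma_t|\le\varepsilon_1t^{-5/2}\rho_1^{-n-i}(n+i)!^s\,t^{\kappa(n+i-N)_+}.$$

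By (B3), $\mathbf g$ has norm $\lesssim\varepsilon_1$, even with $4\rho$ in place of $\rho$. On $[T/8,T]$, the functions $\mathbf g-\bar{\mathbf g}_T$ and $T\partial_t\mathbf g$ have norm $\lesssim\varepsilon_1T^{-3/2+C\kappa}$.

**Lemma 2.1.** *The functions $\mathbf u$, $\partial_t\mathbf u$ and $\partial_z\mathbf u$ have norm $\lesssim\varepsilon_1$. If $G$ is admissible, then $G$, $\partial_tG$, $\partial_\vartheta G$ and $\partial_pG$ have norm $\lesssim1$. The same holds for $\bar G$ with the weights $M_a(T/2)$. Moreover, for $d>3J$,*
$$\Big|Z^aG-\sum_{|j|\le J}\binom ajZ^j(\partial_{\mathbf u}G)\cdot Z^{a-j}\mathbf u\Big|\lesssim d^{-\sigma J}M_a.\tag{2.9}$$

*Proof.* As long as $\mathbf u$ has small norm, (2.5) bounds $m$ and $\nu$ by $C\varepsilon_1$, and then (2.2) bounds $\mathbf u$ by $C\varepsilon_1$. Continuity in $t$ gives the first claim.

Let $\varrho_i=\int w^if\,dw$. In physical coordinates,
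$$m_x=\varrho_0,\quad m_t=-\varrho_1,\quad U_{tx}=-k\varrho_1,\quad U_{tt}=k\varrho_2+\int_{x_-}^x(kU_x\varrho_0-k'\varrho_2).$$
By (2.5) and the bounds for $I$ and $\partial_zI$, these functions have norm $\lesssim\varepsilon_1$. Differentiating (2.2) now bounds $\nabla\mathbf u$, and the chain rule bounds $G$ and $\nabla G$.

For (2.9), expand $G$ in powers of $\mathbf u$. The displayed sum collects the terms in which one factor $\mathbf u$ receives at least $d-J$ derivatives. If the coefficient receives that many, its larger radius gains $2^{-d}$. In every other term the factors can be split into two groups, each receiving more than $J$ derivatives, and (2.7) applies. ∎

## 3. Very high derivatives

**Proposition 3.1.** *If $T^{1+\theta}\le d\le T_*^2$, then $|Z^af(T)|\le\frac12\varepsilon_1M_a(T)$.*

*Proof.* For $t\le T$ we have $\mu=t^{(1+\theta)s}$, $\Lambda\ge t$ and $\Sigma\ge t^2$. By (2.3),
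$$(\partial_\vartheta+A\partial_t+B\partial_p)Z^af=-\sum_{0\ne j\le a}\binom aj\Big(Z^j(e^{-p}A)\,\mathcal DZ^{a-j}f+Z^jB\,\partial_pZ^{a-j}f\Big).$$
We write $\partial_p=S-t\partial_t$ on the right and distinguish three cases.

*Case $|j|\le J$.* If $j_2=0$, the term with $A$ is $\lesssim\varepsilon_1(d/\mu)M_a$. If $j_2\ge1$, then (B2) and (B3) give $|Z^jA|\lesssim t^{-3/2+C\kappa}$, so this term is $\lesssim\varepsilon_1d\,t^{-3/2+C\kappa}M_a$. The term with $B$ is $\lesssim\varepsilon_1d\,\mu\,t^{-5/2+C\kappa}M_a$.

*Case $|a-j|\le J$.* Apply Lemma 2.1 after one derivative has been taken. This gives
$$|Z^j(e^{-p}A)|+|Z^jB|\lesssim(\Lambda^{-1}+t\Sigma^{-1})M_j\lesssim t^{-1}M_j.$$
The factor containing $f$ is $\lesssim\varepsilon_1t$, so these terms are $\lesssim\varepsilon_1M_a$.

*Remaining terms.* They lose a factor $d^C$ and gain $d^{-\sigma J}$ by (2.7).

The right-hand side is therefore $\lesssim\varepsilon_1d\,t^{-1-\theta}M_a$. Since $\partial_tM_a\ge\kappa dM_a/2t$, it is at most $\frac14\varepsilon_1A\,\partial_tM_a$ when $T_0$ is large. Integrate along characteristics and use (2.8). ∎

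## 4. Decay of the field

Let $N\le D\le T^\theta$. In this section we freeze at time $T$ and work on $[T/8,T]$, using the norm $\|\cdot\|$ of order $D$ with the weights $M_a(T)$. We write $q=O(T^{-r})$ if
$$\|q\|\lesssim\varepsilon_1(DT^\kappa)^CT^{-r}.$$
We write $q=O_0(T^{-r})$ if, in addition, $C$ does not depend on $C_0$.

Applying $S$ or $\partial_t$ preserves these classes. We lose only a bounded number of derivatives, so we start at a slightly higher order, where (B2) still applies. A *static coefficient* $c$ is a time-independent function such that $c$ and $\partial_\vartheta c$ have norm $\lesssim(DT^\kappa)^C$, with $C$ absolute.

We use two elementary facts:
$$t\partial_t=S-\alpha\partial_z\ \text{ on functions of }(t,z),\qquad\|q-\langle q\rangle_T\|\lesssim DT\|\partial_tq\|.\tag{4.1}$$
The second follows by iterating $S(q-\langle q\rangle_T)=Sq-\langle Sq\rangle_T+\langle t\partial_tq\rangle_T$.

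Define
$$\Pi q=\frac1{\bar P}\oint q\bar A,\qquad\mathsf Aq=(1-\Pi)\int_0^\vartheta\Big(q-\frac{\bar A}{\bar P}\oint q\Big)d\vartheta',\qquad\mathsf Rq=-\mathsf A(\bar Aq).$$
The operator $\Pi$ is the orthogonal projection onto functions of $p$ in $L^2(\bar{\mathcal V}^td\vartheta\,dp)$.

### 4.1. Averaging

**Lemma 4.1.** *Let $q$ be compactly supported in $p$, with $q,\partial_\vartheta q=O(1)$. Let $b=b(t,z)=O(T^{-r})$ and $\mathsf O\in\{1,\Pi,\mathsf A\}$. Then*
$$\partial_zI[c\,\partial_tq]=O(T^{-1/2}),\qquad I[c\,\mathsf O(b\,\partial_tq)]=O(T^{-r-1/2}).$$
*The first bound also holds with $O_0$ in both hypothesis and conclusion.*

*Proof.* Applying $Z^a$ produces expressions of the same form, so by (2.7) it suffices to bound their supremum.

Both expressions are built from integrals $\int\Theta\,\partial_tq\,dv$ along lines $z'=\text{const}$; in the second, these are then integrated against $b(t,z')\,dz'$. The weight $\Theta$ is formed from static coefficients, the indicator $1_{Q<z}$, and integrals of these in $\vartheta$. Since $Q$ is monotone in $p$, the weight is uniformly bounded and has uniformly bounded variation along each line.

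Let $X_H=v\partial_z-\Psi'\partial_v$, which is a smooth multiple of $\partial_\vartheta$. Then
$$t\partial_tq=Sq-\frac\alpha vX_Hq-\frac\lambda v\partial_vq.$$
The region $|v|\le T^{-1/2}$ contributes $T^{-1/2}$. On its complement, one integration by parts gives $T^{-1}T^{1/2}$. ∎

The lemma also applies when $b$ is a component of $\mathbf g-\bar{\mathbf g}$, or is $\gamma_t$ or $t\gamma_t$. In that case we write $b\,\partial_tq=\partial_t(bq)-b_tq$.

Let $F=\langle\Pi f\rangle_T$, $g=f-F$ and $g_{\neq}=(1-\Pi)g$. By (2.3),
$$\partial_\vartheta g+\bar A\partial_tg=r,\qquad r=-(A-\bar A)\partial_tf-B\partial_pf=O(T^{-3/2}).$$
Expand $A$ and $B$ around their frozen values and use $\partial_p=S-t\partial_t$. This shows that $r=\sum b\,\partial_t(cg)+O(T^{-5/2})$, with $b=O(T^{-3/2})$ as above.

Averaging in $\vartheta$ and using (4.1) gives $\Pi g=O(T^{-1/2})$. Also
$$g_{\neq}=\partial_t\mathsf Rg_{\neq}+\mathsf Ar.\tag{4.2}$$
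So $g=\partial_tq+O(T^{-1/2})$ with $q$ as in Lemma 4.1, and therefore
$$I[c\,\mathsf O(bg)]=O(T^{-r-1/2})\quad\text{if }b=O(T^{-r}).\tag{4.3}$$

Put
$$I_1[q]=I[q\bar{\mathcal V}^t],\qquad\bar k=k(\bar x)\bar x_z,\qquad I_2[q]=\int_{x_-}^z\bar kI_1[q]\,dz'.$$
By (4.1), each $\partial_t$ applied to $I_2$ or $I_1$ gains $T^{-1}$ at the cost of one $\partial_z$. Lemma 4.1 gives $I_1[\mathsf Ar]=O(T^{-2})$. Iterating (4.2) twice gives
$$I_1[g_{\neq}]=\partial_t^2I_1[\mathsf R^2g_{\neq}]+O(T^{-2})=O_0(T^{-3/2})+O(T^{-2}).\tag{4.4}$$
Iterating it three times gives
$$\partial_tI_2[g_{\neq}]=\partial_tq_1+O(T^{-3}),\qquad q_1=\partial_t^3I_2[\mathsf R^3g_{\neq}]=O_0(T^{-5/2}).\tag{4.5}$$
In both main terms, the last half power of $T$ comes from the first bound of Lemma 4.1.

### 4.2. The time derivative of the potential

**Lemma 4.2.** *We have $\nu=\partial_t\nu_1+\nu_2$ with $\nu_1=O_0(T^{-5/2})$ and $\nu_2=O(T^{-3})$.*

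*Proof.* Write $\langle\!\langle q\rangle\!\rangle=\int q\mathcal V^td\vartheta\,dp$. By Liouville's theorem, $\frac d{dt}\langle\!\langle q\rangle\!\rangle=\langle\!\langle\dot q\rangle\!\rangle$.

Let $\mathsf k'=k$, and let $\Xi=\big(\mathsf k(x(t,z))-\mathsf k(x(t,Q))\big)1_{Q<z}$. Let $\Xi_0$ be the result of applying $\Pi$ to the frozen version of $\Xi$. Since $F$ is even in $w$, we have $\nu=-\langle\!\langle gkw1_{Q<z}\rangle\!\rangle$. Also $\dot g=-F_p\dot p$. Differentiating $\langle\!\langle g\Xi\rangle\!\rangle$ and $\langle\!\langle g\Xi_0\rangle\!\rangle$ gives
$$\nu=\frac d{dt}\langle\!\langle g(\Xi-\Xi_0)\rangle\!\rangle+\langle\!\langle F_p\dot p(\Xi-\Xi_0)\rangle\!\rangle+\langle\!\langle g\dot p\,\partial_p\Xi_0\rangle\!\rangle-kx_t\langle\!\langle g1_{Q<z}\rangle\!\rangle.$$
We have $\dot p,x_t=O(T^{-5/2})$. By (2.4) and (4.3), the last two terms are $O(T^{-3})$.

The difference $\langle\!\langle g(\Xi-\Xi_0)\rangle\!\rangle-I_2[g_{\neq}]$ vanishes at $z=x_-$. Its $z$-derivative is
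$$(kx_z-\bar k)\langle\!\langle g1_{Q<z}\rangle\!\rangle+\bar kI_1\big[(1-\Pi)\big(g(\mathcal V^t/\bar{\mathcal V}^t-1)\big)\big],$$
which is $O(T^{-2})$ by (4.3). By (4.1), its time derivative is $O(T^{-3})$. So (4.5) shows that the first term in the formula for $\nu$ is $\partial_tq_1+O(T^{-3})$.

In the second term, $1-\Pi$ annihilates the contribution of $\gamma_t(t,H)$ to (2.4). This term therefore equals
$$\mathcal K\nu+O(T^{-4}),\qquad\mathcal K\nu=I_2\big[(1-\Pi)(F_p\,p'\,\bar{\mathcal U}_H^{-1}\nu)\big].$$
The operator $\mathcal K$ commutes with $\partial_t$. It remains to invert $1-\mathcal K$, although $F_p$ contains one more derivative than we control.

In $Z^a(F_p\nu)$, the extra derivative is harmless when fewer than $N$ derivatives fall on $F_p$. When both factors receive at least $N$, it is absorbed by (2.7) and by the gain $T^{-\kappa N}$ in the weights. Hence, indicating the order by a subscript,
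$$\|\mathcal K\nu\|_{N-1}\lesssim\varepsilon_1\|\nu\|_{N-1},\qquad\|\mathcal K\nu\|_D\lesssim\varepsilon_1\|\nu\|_D+\varepsilon_1(DT^\kappa)^{3}\|\nu\|_{N-1}.$$
The Neumann series converges and preserves the classes $O$ and $O_0$. ∎

### 4.3. The gauge and the force

**Lemma 4.3.** *The bound (B3) holds with $t^{-5/2}$ replaced by $C't^{-3+C\kappa}$, where $C'\lesssim1$. Moreover, for $H\in I_2$ and $n\le N_*$,*
$$|\partial_p^n(\bar P-e^p)|\lesssim\varepsilon_1T^{-2+C\kappa+\kappa(n-N)_+}.\tag{4.6}$$

*Proof.* Let $A_0$ be $A$ with $\varphi_t$ and $\gamma_t$ set to zero. Then $P(t,\mathcal U)=\oint A_0$. Differentiating the area enclosed by an orbit gives
$$\partial_tP=-\partial_E\oint\nu A_0.$$
By Lemma 4.2, $\oint\nu A_0=\partial_tO(t^{-5/2})+O(t^{-3})$. This remains true with $\partial_t$ taken at fixed $E$, since the two time derivatives differ by $\gamma_t\partial_E$.

In the variables $(t,E)$, the derivative $\partial_E$ is a multiple of $S-t\partial_t$, with a coefficient controlled by (B3). Inside $\langle\cdot\rangle_t$ we can therefore trade each $\partial_E$ for $S$ and a derivative of $\chi_1$. We also move the explicit $\partial_t$ onto $\chi_1$. For $n\le N_*$ and all $i$ this yields
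$$|\partial_E^n(t\partial_t)^i\partial_tP^{\rm av}|\lesssim\varepsilon_1K^ii!^s\,t^{-3+C\kappa+\kappa(n-N)_+},$$
with $K$ depending only on $\chi_1$. In particular, $\|P^{\rm av}-P_0\|_{C^{N_*}}\lesssim\varepsilon_1t^{6+C\kappa}$.

Convolution with $\chi_{2,t}-\delta_0$, or with $(t\partial_t)^i\chi_{2,t}$ for $i\ge1$, annihilates polynomials of degree at most $N_*$. It therefore gains $t^{-\kappa(N_*-n)}$ from $C^{N_*}$ to $C^n$. Derivatives beyond order $N_*$ are put on the kernel, at the cost of $t^\kappa$ each. It follows that
$$|\partial_E^n(P^\flat-P^{\rm av})|\lesssim\varepsilon_1t^{-2+C\kappa+\kappa(n-N)_+}\qquad(n\le N_*),$$
and that $\partial_tP^\flat$ satisfies the bound claimed for $\gamma_t$.

The weights $t^{\kappa(n-N)_+}$ are compatible with Faà di Bruno's formula. So the Gevrey implicit function theorem transfers this bound to $\gamma_t$, with a radius $\rho_1$ independent of $\rho$ and $T_0$.

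For (4.6), note that the terms of $\oint(A_0-\bar A)$ that are linear in $\varphi-\bar\varphi$ and $\varphi_z-\bar\varphi_z$ have zero time average. The quadratic terms are $O(T^{-3})$, and the gauge increments are now $O(T^{-2})$. Hence $\bar P=\langle P(\cdot,\mathcal U(\cdot,H))\rangle_T+O(T^{-2})$. Replacing $\mathcal U(t,H)$ by $\mathcal U(T,H)$ in the average costs another $O(T^{-2})$, with derivatives in $H$ estimated as above. Now use (2.6). ∎

**Proposition 4.4.** *We have $\varphi-\bar\varphi=X_1+X_2$, with*
$$X_1=O(T^{-5/2}),\qquad X_2=O(T^{-2}),\qquad\partial_tX_2=O(T^{-3}).$$
*Moreover $\varphi_t=O_0(T^{-5/2})$ and $\mathbf u-\bar{\mathbf u}=O_0(T^{-3/2})$. Thus (B2) holds with constant $\frac12\varepsilon_1$ for $d\le T^\theta$, if $C_0$ is large.*

*Proof.* For small $\theta$, every $O(T^{-r-1/2})$ is $O_0(T^{-r})$. By (2.2) and Lemmas 4.2 and 4.3,
$$\varphi_t=\partial_t(\bar G_1\nu_1)+O(T^{-3}).$$
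Together with (4.1), this gives the decomposition and the bound for $\varphi_t$.

It remains to estimate $\varphi_z$. Insert $f=F+g$ into (2.5). The contribution of $F$ to $m$ differs from a static function by at most $C\varepsilon_1\|\varphi_z-\bar\varphi_z\|+O(T^{-2})$. By (4.3), the contribution of $g$ is
$$I_1[g_{\neq}]+\langle\!\langle g\,\Pi1_{Q<z}\rangle\!\rangle+O(T^{-2}).$$
The first term is covered by (4.4). The second has time derivative
$$\langle\!\langle g\dot p\,\partial_p\Pi1_{Q<z}\rangle\!\rangle-\langle\!\langle F_p\dot p\,\Pi1_{Q<z}\rangle\!\rangle=O_0(T^{-5/2}).$$
Here we used $\partial_p1_{Q<z}=-\alpha(z)\partial_z1_{Q<z}$ and the improved bounds for $\nu$ and $\gamma_t$. By (4.1), this second term is static up to $O_0(T^{-3/2})$.

By (2.2), $\varphi_z$ is then static up to $O_0(T^{-3/2})+C\varepsilon_1\|\varphi_z-\bar\varphi_z\|$. Subtract the time average and absorb the last term. ∎

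## 5. Straightening the flow and low derivatives

Freeze at some time $T'$, and put
$$\Gamma=\int_0^\vartheta(\bar A-\bar P)\,d\vartheta',\qquad\tau=t-\Gamma.$$
In the coordinates $(\tau,\vartheta,p)$ define
$$\mathcal T=\partial_\vartheta+e^p\partial_\tau,\qquad\tilde S=\tau\partial_\tau+\partial_p,\qquad\tilde Z^a=\tilde S^{a_1}\partial_\tau^{a_2}.$$
The operators $\tilde Z^a$ commute with $\mathcal T$. The orbits of $\mathcal T$ are labelled by $p$ and $\xi=\vartheta-e^{-p}\tau$. With $W=\mathcal V-\jmath\mathcal T$, which is divergence free, equation (2.3) takes the two forms
$$\mathcal Tf=-A'\partial_\tau f-B\partial_pf=-\jmath^{-1}\operatorname{div}(fW),\qquad A'=A-\bar A+\bar P-e^p-B\Gamma_p.\tag{5.1}$$

**Lemma 5.1.** *For the weights $M_a(t)$ with $t\ge T'$, and orders $D\le2t^{1+\theta}$, the norms defined by $Z^a$ and by $\tilde Z^a$ are equivalent.*

*Proof.* We have $\tilde S=S+\Gamma_1\mathcal D$, where $\Gamma_1=\partial_p(e^{-p}\Gamma)$ has norm $\lesssim1$ by Lemma 2.1. Since $\mathcal D$ commutes with $S$ and with $\Gamma_1$,
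$$\tilde S^n=\sum_l\frac1{l!}\sum_{\substack{i_0+\dots+i_l=n\\i_1,\dots,i_l\ge1}}\frac{n!}{i_0!\cdots i_l!}\prod_{r=1}^l\partial_p^{i_r-1}\Gamma_1\cdot S^{i_0}\mathcal D^l.\tag{5.2}$$
The multinomial coefficient is at most $n^l$ times the one for $(i_0,i_1-1,\dots,i_l-1)$. By (2.7), the $l$-th group contributes at most $(Kn/\mu)^lM_a/l!$, with $K\lesssim1$. Since $n/\mu\lesssim(d+1)^{-\sigma}$, the sum converges. The converse follows by changing the sign of $\Gamma_1$. ∎

**Proposition 5.2.** *If $d\le T^\theta$, then $|Z^af(T)|\le\frac12\varepsilon_1M_a(T)$.*

*Proof.* First let $d\le N$, and take $T'=T$. Sum (B2) and (B3) over dyadic times between $t$ and $T$, and use (4.6). At orders up to $N$ and for $T_1\le t\le T$, this bounds $A'$ and $tB$ by $Ct^{-3/2+C\kappa}$. So (5.1) gives $|\mathcal T\tilde Z^af|\lesssim\varepsilon_1t^{-3/2+C\kappa}$. Integration from $T_1$ yields
$$|Z^af(T)|\lesssim C(T_0)\varepsilon+\varepsilon_1T_1^{-1/4},$$
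which proves the claim in this case.

Now let $d>N$. Take $T'=T^{3/4}$ and work on $[T',T]$, with the weights $M(T)$ and orders up to $T^\theta$. Dyadic summation bounds $A-\bar A$ and $tB$ by $CT^{-9/8+C\theta}$.

The same bound holds for $\bar P-e^p$. At orders up to $N_*$ this is (4.6). At higher orders it follows from $M_j(T')\le T^{-2}M_j(T)$. Integrating (5.1) and using Lemma 5.1 gives
$$|Z^af(T)|\lesssim\varepsilon_1\big(M_a(T')+T^{-1/9}M_a(T)\big).$$
Since $M_a(T')\le T^{-\kappa/4}M_a(T)$, the claim follows. ∎

From now on $T'=T$. For a vector field $G$, let $G^{(a)}$ be obtained by applying the Lie derivatives along $\tilde S$ and $\partial_\tau$. These two fields have constant divergence, so $\operatorname{div}G^{(a)}=\tilde Z^a\operatorname{div}G$.

The next lemma shows that the slowly decaying part of the field is smaller on average along an orbit.

**Lemma 5.3.** *Let $|j|\le N/4$ and $H\in I_2$, and work on $[T/8,T]$.*

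*(i) Let $c$ be the $\tau$- or $\vartheta$-component of $W^{(j)}$, or $T$ times its $p$-component. Then $|c|\lesssim T^{-3/2+C\kappa}$. The integral of $c$ over any orbit segment of length at most one is $\lesssim T^{-2+C\kappa}$.*

*(ii) For $g=\tilde Z^jf$ there is a function $g_0(\xi,p)$ with*
$$\|g_0\|_{C^{N/2}}\lesssim\varepsilon_1,\qquad|g-g_0|\lesssim\varepsilon_1T^{-1+C\kappa}.$$

*Proof.* We use Section 4 with $D=N$.

(i) Up to errors $O(T^{-2})$, the function $c$ is a combination of $X_z$ and $tX_t$, where $X=Z^i(\varphi-\bar\varphi)$ and $|i|\le|j|$. The coefficients are Lipschitz along orbits. Since $tX_t=SX-\alpha X_z$ and $SX=O(T^{-2})$, it suffices to treat $X_z=O(T^{-3/2})$. Along an orbit,
$$Q_\vartheta X_z=\mathcal TX-(\mathcal Tt)X_t.$$
Away from the turning points, an integration by parts gives $O(T^{-2})$.

Near the turning points $\alpha\ne0$, and we split $X=X_1+X_2$ as in Proposition 4.4. By (4.1), $\partial_zX_2=O(T^{-2})$ and $\partial_zX_1=O(T^{-3/2})$ there. For $X_1$, the set $|Q_\vartheta|\le T^{-1/2}$ contributes $O(T^{-2})$. On its complement, integration by parts gives $O(T^{-5/2}T^{1/2})$.

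(ii) The argument for (i) also applies to $\tilde Z^jA'$ and $T\tilde Z^jB$. By (5.1), $\mathcal Tg$ is a sum of such functions multiplied by derivatives of $f$ that are Lipschitz along orbits. Hence $g$ varies by at most $C\varepsilon_1T^{-1+C\kappa}$ along each orbit.

Let $g_0$ be the average of $g$ along the orbit with weight $\chi_1(\tau/T)\,d\tau/T$. At fixed $\vartheta$, the derivatives $\partial_p$ and $\partial_\xi$ act on the integrand as $\tilde S$ and $-e^p\partial_\tau$. So (B1) and Lemma 5.1 bound $g_0$ in $C^{N/2}$. ∎

## 6. Estimates for the free flow

Let $\mathcal S$ be the space of functions $c(\vartheta,p)$ such that $c$ and $\partial_\vartheta c$ remain bounded under up to $N/2$ applications of $\partial_p$ and $\alpha(Q)\partial_\vartheta$. By Lemma 2.1, $\Gamma$, the frozen admissible functions, and their $p$-derivatives of order at most $N/4$ are bounded in $\mathcal S$.

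Let $\mathcal I=[T-R,T]$, where $1\le R\ll T$. Let $\chi^n(t)$ be a partition of unity with $\chi^n$ supported in $|t-n|\le1$.

In this section $c$ is bounded in $\mathcal S$ and compactly supported in $p$. The function $\psi(t,z)$ is supported in $t\in\mathcal I$, and $\|\psi\|$ is its norm in $L^2_tH^1_z$. We define the *kicks*
$$K_n(\xi,p)=\int c\,\chi^n\psi\,d\vartheta,$$
where the integral is along the orbit of $\mathcal T$ with labels $(\xi,p)$. Let $\hat K_n(\ell,\eta)$ be the Fourier transform in $\xi$ and $y=e^{-p}$.

We use the following case of Hörmander's theorem on Fourier integral operators ([H, §4.3]; see also [S, Ch. XI, §3]). *Let $z=\zeta(t;q)$, $q\in\mathbb R^2$, be a family of curves with $\det\partial_q(\zeta,\zeta_t)\ne0$. Then integration along these curves, with a smooth compactly supported amplitude, maps $L^2(\mathbb R^2)$ to $H^{1/2}(\mathbb R^2)$. The bound depends on finitely many derivatives of the curves and of the amplitude.*

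**Lemma 6.1.** *We have*
$$\sum_n\sum_\ell\int\langle\ell,\eta-\ell n\rangle^3|\hat K_n(\ell,\eta)|^2d\eta\lesssim\|\psi\|^2.$$

*Proof.* The $n$-th term is the squared $H^{3/2}$ norm of $K_n$ in the variables $(\vartheta,y)$ on the slice $\tau=n$. Equivalently, we may label the orbits by $(t_0,p)$, with $t=t_0+e^p\vartheta+\Gamma$.

Take one derivative in $t_0$ or $p$. Where $\psi_t$ appears, use
$$\psi_t=\frac{\mathcal T\psi-Q_\vartheta\psi_z}{\mathcal Tt}\tag{6.1}$$
and integrate by parts. It then suffices to prove a bound from $L^2$ to $H^{1/2}$, for amplitudes that are bounded under $\partial_p$ and $\alpha\partial_\vartheta$.

Near the turning points, $\alpha\ne0$, so the amplitudes and curves are $C^{N/2}$. Also $dz/dt=v+O(\varepsilon_1)$ in $C^1$, so the determinant above does not vanish. Hörmander's theorem applies.

Away from the turning points, write the orbits as $t=t_0+\varsigma(z,p)$. The amplitude and $\varsigma_z=1/v+O(\varepsilon_1)$ are smooth in $p$ at fixed $z$, and $|\varsigma_{zp}|\gtrsim1$. After a Fourier transform in $t$, with dual variable $\omega$, we obtain an operator with phase $\omega\varsigma(z,p)$.

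Integration by parts in $p$ bounds the kernel of this operator composed with its adjoint by $C\langle\omega(z-z')\rangle^{-2}$. So the operator has norm $\lesssim\langle\omega\rangle^{-1/2}$, and its $p$-derivative has norm $\lesssim\langle\omega\rangle^{1/2}$. Interpolation finishes the proof. ∎

Put
$$\mathfrak a(\ell,\eta)^2=\sum_n\langle\ell,\eta-\ell n\rangle^{-3},\qquad\Delta=1+\min_n|\eta-\ell n|,$$
where $n$ runs over the integers within distance one of $\mathcal I$. Then
$$\mathfrak a\lesssim R^{1/2}\Delta^{-3/2},\qquad\mathfrak a\lesssim|\ell|^{-3/2}\quad(\ell\ne0).\tag{6.2}$$
By Cauchy–Schwarz and Lemma 6.1,
$$\sum_n|\hat K_n|\le\mathfrak a\,\mathfrak w,\qquad\|\mathfrak w\|_{\ell^2L^2}\lesssim\|\psi\|,\tag{6.3}$$
where $\mathfrak w^2=\sum_n\langle\ell,\eta-\ell n\rangle^3|\hat K_n|^2$.

**Lemma 6.2.** *Let $Y$ solve $\mathcal TY=c\psi$ and vanish either for $t\ge T$ or for $t\le T-R$. On the slab $B_n=\{|t-n|\le1\}$ we can write $Y=Y_n'+Y_n''$, where $Y_n''$ is, up to sign, a sum of kicks $K_{n'}$ with $|n'-n|\ge2$. Moreover*
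$$\sum_n\|Y_n'\|^2_{H^1(B_n)}\lesssim\|\psi\|^2,\qquad\|\partial_{\tau,\vartheta}Y_n''\|_{L^2(B_n)}+R^{-1}\|\partial_pY_n''\|_{L^2(B_n)}\lesssim\|\psi\|.$$
*In particular, in $L^2(t\in\mathcal I)$,*
$$\|\partial_{\tau,\vartheta}Y\|\lesssim R^{1/2}\|\psi\|,\qquad\|\partial_pY\|\lesssim R^{3/2}\|\psi\|.$$

*Proof.* Let $Y_n'$ be the contribution of the pieces $\chi^{n'}\psi$ with $|n'-n|\le1$. It is an integral over a bounded time, and (6.1) bounds its derivatives. For $Y_n''$ use (6.3) and the bounds $|\ell|\mathfrak a\lesssim1$ and $|\eta-\ell\tau|\mathfrak a\lesssim R$, which follow from (6.2). ∎

The next lemma is the key estimate. Its last term is the contribution of the echoes.

**Lemma 6.3.** *Let $K_n$ and $K'_n$ be kicks of $\psi$ and $\psi'$. Let $g_0(\xi,p)$ be bounded in $C^{N/2}$ and compactly supported in $p$. Then, with $\{\cdot,\cdot\}$ the Jacobian in $(\xi,y)$ and for some small $c_*>0$,*
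$$\sum_{n,n'}\Big|\int K_n\{g_0,K'_{n'}\}\,d\xi\,dy\Big|\lesssim\Big(\|\psi\|+\frac{R^2}T\big\|\mathfrak w\,1_{|\eta|\ge c_*T^2/R,\ |\ell|\le|\eta|}\big\|_{\ell^2L^2}\Big)\|\psi'\|.$$
*In the last norm one may also restrict to $\Delta\le|\eta|$.*

*Proof.* Let $(r,\zeta)$ be the frequency of $g_0$. Let $\mathfrak a'$ and $\Delta'$ be the values of $\mathfrak a$ and $\Delta$ at $(\ell+r,\eta+\zeta)$. By Plancherel and (6.3), it suffices to study
$$\mathfrak b=|r\eta-\ell\zeta|\,\mathfrak a\,\mathfrak a'.$$
Powers of $\langle r,\zeta\rangle$ are harmless, and we omit them.

If $r=0$, then $\mathfrak b\lesssim1$ by (6.2). If $r\neq0$, the definitions of $\Delta$ and $\Delta'$ give
$$|r|T\lesssim|\ell|R+|\zeta|+\Delta+\Delta'.$$
Also $|\eta|\lesssim|\ell|T+\Delta$. There are three cases.

*Case 1: $|\zeta|\gtrsim T$.* Then $\mathfrak b\lesssim TR\lesssim|\zeta|^2$, which is harmless.

*Case 2: $\max(\Delta,\Delta')\gtrsim T$.* This is the interaction with a caustic. By symmetry we may assume $\Delta\ge\Delta'$. If $\ell+r\ne0$, then
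$$\mathfrak b\lesssim(|\ell|T+\Delta)R^{1/2}\Delta^{-3/2}|\ell+r|^{-3/2}\lesssim(R/T)^{1/2}.$$
If $\ell+r=0$, then $|r\eta-\ell\zeta|\le|r|\Delta'$, so $\mathfrak b\lesssim RT^{-3/2}$.

*Case 3: neither of the above.* Then $|\ell|\gtrsim|r|T/R$ and $\Delta\ll T$. Hence $|\eta|\sim|\ell|T\gtrsim T^2/R$ and $|\ell+r|\sim|\ell|$. Therefore $\mathfrak b\lesssim T\ell^{-2}\lesssim R^2/T$. ∎

## 7. Intermediate derivatives

**Proposition 7.1.** *If $T^\theta\le d\le T^{1+\theta}$, then*
$$|Z^af(T)|+\sup_{[T/8,T]}|Z^a\mathbf u|+|Z^a\bar{\mathbf u}_T|\le\varepsilon_1T^{-10}M_a(T).$$

*Proof.* We work on $\mathcal I=[T-R,T]$, with
$$R=1+\frac{T(\log T)^2}d.$$
Let $b$ be a multi-index with $|b-a|\le2(\log T)^2$. We call a term *negligible* if it is bounded by $\varepsilon_1T^{-r}M_b(T)$, where $r$ can be made as large as we wish by increasing $J$ and $N$. Fixed powers of $T$ are then harmless.

By (2.7), Lemma 2.1 and (5.2), the following hold up to negligible terms.

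- In a product, all but at most $J$ derivatives fall on one factor, and this factor is $f$ or $\mathbf u$. Indeed, top derivatives of frozen, gauge or fixed coefficients gain $2^{-\kappa d/2}$.
- The low-order factors obtained from admissible functions equal elements of $\mathcal S$, up to errors $\lesssim T^{-3/2+C\kappa}$.
- The operators $\tilde Z^b$ and $Z^b$ are combinations of each other with *neighbouring* indices $b'$, meaning $|b'-b|\lesssim J$. The coefficients have size $\lesssim M_b/M_{b'}$ in $\mathcal S$. The same applies when $Z^b$ is commuted with $\partial_t$ or $\partial_z$.
- Terms supported in $t\le T-R/2$ can be dropped, since $M_b(T-R/2)\le e^{-\kappa(\log T)^2/4}M_b(T)$. We may therefore insert a smooth cut-off vanishing for $t\le T-R$, and we do so without comment.

Define, with $L^2$ norms over $t\in\mathcal I$,
$$\mathfrak f=\max_b\frac{\|\tilde Z^bf\|_{L^2}}{2^{|b-a|}M_b},\qquad\mathfrak u=\max_b\frac{\|Z^b\mathbf u\|_{L^2}}{2^{|b-a|}M_b}.$$
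The indices with $|b-a|>(\log T)^2$ contribute negligibly, so we estimate only the others. Below, quantities of order $b$ are divided by $2^{|b-a|}M_b$, and negligible terms are omitted. Sums over neighbouring indices cost only a constant.

By (4.1), we have $\|Z^b\varphi\|_{H^1}\lesssim\mathfrak u$ and
$$\|\partial_tZ^b\varphi\|_{L^2}\lesssim\min(1,\Sigma/T)\,\mathfrak u.\tag{7.1}$$

*Step 1: the distribution function.* We claim that
$$\mathfrak f\lesssim TR^{1/2}\mathfrak u,\qquad\|\mathcal T\tilde Z^bf\|_{L^2}\lesssim TR^{1/2}\mathfrak u.\tag{7.2}$$
Apply $\tilde Z^b$ to the first form of (5.1). The terms with the top derivatives on $f$ have norm at most
$$CT^{C\kappa}\big(T^{-3/2}\Lambda+T^{-5/2}\Sigma\big)\mathfrak f\le T^{-1/4}R^{-1}\mathfrak f.$$
The terms with the top derivatives on $A'$ have norm $\lesssim\mathfrak u$.

For the terms with the top derivatives on $B$, recall that $B$ vanishes when $\varphi_t=\gamma_t=0$. So $\tilde Z^{b'}B$ is a sum of terms $c\,\partial_tZ^{b''}\varphi$ with $c\in\mathcal S$, plus an error of norm $\lesssim T^{-3/2+C\kappa}\mathfrak u$. By Lemma 5.3(ii), the low-order factor is
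$$\partial_p\tilde Z^jf=-tg_0+O(T^{C\kappa}),$$
with $g_0$ constant along orbits.

Up to errors of norm $\lesssim T^{C\kappa}\mathfrak u$, the remaining source is thus a sum of terms $Tg_0\,c\,\partial_t\psi$, where $\psi=(t/T)Z^{b''}\varphi$. Such a source produces the solution $Tg_0\,\partial_\tau Y$, with $Y$ as in Lemma 6.2. This solution has norm $\lesssim TR^{1/2}\mathfrak u$.

Integrating the other sources along orbits costs a factor $R$. Absorbing $T^{-1/4}\mathfrak f$ gives the first bound in (7.2). The second follows from the bounds for the sources.

*Step 2: reduction to a pairing.* By (2.2), $\mathfrak u$ is controlled by the $L^2$ norms of $Z^bm$ and $Z^b\nu$. Testing $I[q]$ against an $L^2$ function is the same as testing $q$ against a primitive $\psi\in L^2_tH^1_z$. So (2.5) and (2.9) give
$$\mathfrak u\lesssim\mathfrak m+\varepsilon_1\mathfrak u+T^{-3/2+C\kappa}\mathfrak f,\qquad\mathfrak m=\sup\Big|\int c\,\psi\,\tilde Z^bf\,d\tau\,d\vartheta\,dp\Big|.\tag{7.3}$$
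The supremum is over $b$, over $\|\psi\|\le1$, and over $c$ in the unit ball of $\mathcal S$ with support in $\{H\in I_2\}$.

Let $Y$ solve $\mathcal TY=c\psi$ and vanish for $t\ge T$. Use the divergence form of (5.1) and integrate by parts. The $p$-derivatives of $\jmath^{-1}$ commute with $\mathcal T$, so they can be absorbed into $c$. Hence $\mathfrak m$ is bounded by terms of the form
$$\mathrm I=\int\tilde Z^{b'}f\ W^{(j)}\cdot\nabla Y,\qquad\mathrm{II}=\int\tilde Z^jf\ W^{(b')}\cdot\nabla Y,\qquad|j|\le J.$$

*Step 3: the terms $\mathrm I$.* Insert the partition $\chi^n$ and split $Y=Y_n'+Y_n''$. By Lemma 6.2, the parts $Y_n'$ contribute $\lesssim T^{-3/2+C\kappa}\mathfrak f$.

For the parts $Y_n''$, use Lemma 5.3(i). It implies that
$$\Big|\int c\,q\,d\vartheta\Big|\lesssim T^{-2+C\kappa}\int(|q|+|\mathcal Tq|)\,d\vartheta$$
for every $q$ that is compactly supported along an orbit. We take $q=\chi^n\tilde Z^{b'}f\,\partial Y_n''$, which vanishes near $t=T$. Note that $\mathcal T\partial_{\tau,\vartheta}Y_n''=0$ and $\mathcal T\partial_pY_n''=-e^p\partial_\tau Y_n''$.

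By (7.2) and Lemma 6.2, these parts contribute at most
$$CT^{C\kappa}\cdot TR^{1/2}\mathfrak u\cdot\big(T^{-2}R^{1/2}+T^{-3}R^{3/2}\big).$$
Altogether,
$$|\mathrm I|\lesssim T^{C\kappa}(R/T)^{1/2}\mathfrak u.\tag{7.4}$$

*Step 4: the terms $\mathrm{II}$.* Write $\operatorname{curl}$ for the vector field associated with the differential of a one-form. The linearisation of $dw\wedge dx$ with respect to $\varphi$ is
$$d\big((\varphi-\bar\varphi)\varpi\big),\qquad\varpi=\bar w_\varphi\,d\bar x-\bar x_\varphi\,d\bar w.$$
The form $\varpi$ has coefficients in $\mathcal S$ and no $d\tau$ component. By (2.9), $W^{(b')}$ is therefore a sum of fields $\operatorname{curl}(\psi_1\varpi')$, where $\psi_1=Z^{b''}\varphi$ and $\varpi'$ has the same properties as $\varpi$. The error has norm $\lesssim T^{-3/2+C\kappa}\mathfrak u$. By Lemma 6.2 it contributes $\lesssim T^{C\kappa}(R/T)^{3/2}\mathfrak u$.

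Next we replace $\tilde Z^jf$ by the function $g_0$ of Lemma 5.3(ii). The $p$-component of $\operatorname{curl}(\psi_1\varpi')$ is a bounded multiple of $\partial_t\psi_1$. By (7.1) and Lemma 6.2, the replacement costs
$$CT^{-1+C\kappa}\big(R^{1/2}+R^{3/2}\min(1,\Sigma/T)\big)\mathfrak u\le T^{-1/5}\mathfrak u.$$
To check the last inequality, use the bound $1$ in the minimum when $d\ge T^{1/2}$. When $d\le T^{1/2}$, use $\Sigma\lesssim T^\kappa d^{2s}$.

Now write $\psi_1=\sum_n\chi^n\psi_1$ inside the curl, and split $Y=Y_n'+Y_n''$. The parts $Y_n'$ contribute $\lesssim\varepsilon_1\mathfrak u$. Both $g_0$ and $Y_n''$ are constant along orbits, so Stokes' theorem gives
$$\int g_0\,d(\chi^n\psi_1\varpi')\wedge dY_n''=\pm\int K_n\{g_0,Y_n''\}\,d\xi\,dy.$$
Here $K_n$ is the kick of $\psi_1$ with amplitude $\varpi'(\mathcal T)$. We cut off $g_0$ and $\varpi'$ outside the support of $Y$, and apply Lemma 6.3.

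If $R\le T^{1/2}$, the total is $\lesssim\varepsilon_1\mathfrak u$.

If $R>T^{1/2}$, then $d\lesssim T^{1/2}(\log T)^2$, and therefore
$$(T+\Sigma)R/T^2\le T^{-\theta/2}.$$
At fixed $\xi$, the derivative $\partial_p$ acts on the integrand of $K_n$ as $\tilde S$. By (B1) and Lemma 2.1, it costs at most $C(T+\Sigma)$. We may apply it up to $N/4$ times. It follows that the part of $\mathfrak w$ with $|\eta|\ge c_*T^2/R$ and $|\ell|,\Delta\le|\eta|$ is negligible. So the total is again $\lesssim\varepsilon_1\mathfrak u$.

*Step 5: conclusion.* Combining (7.2)–(7.4) with Step 4, we obtain
$$\mathfrak u\lesssim\big(\varepsilon_1+T^{-1/5}+T^{C\kappa}(R/T)^{1/2}\big)\mathfrak u+\text{negligible}.$$
Since $R/T\le2T^{-\theta}(\log T)^2$ and $\kappa\ll\theta$, the first term can be absorbed. Thus $\mathfrak u$ is negligible, and so is $\mathfrak f$ by (7.2).

By (B1), (2.3) and Lemma 2.1, the functions $\tilde Z^bf$ and $Z^b\mathbf u$ have Lipschitz constants $\lesssim\varepsilon_1T^CM_b$. Interpolating with the $L^2$ bounds shows that their suprema on $\mathcal I$ are negligible. We return to $Z^af$ by (5.2). Before time $T-R$, and for $\bar{\mathbf u}_T$, the claim follows from the growth of the weights. ∎

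## 8. Proof of the main theorem

*Step 1: closing the bootstrap.* Propositions 3.1, 5.2 and 7.1 improve the estimate in (B1) at all orders. By (2.4), $|\dot H|\lesssim\varepsilon_1t^{-5/2+C\kappa}$. So $\nabla f$ stays supported within $O(\varepsilon_1)$ of $\{H\in I_0\}$.

Propositions 4.4 and 7.1 improve (B2). They also cover the new orders that enter (B2) as $t$ increases. Lemma 4.3 improves (B3).

The solution remains smooth as long as its support stays in $(x_-,x_+)$. By continuity, the bootstrap assumptions hold up to time $T_*$. Since $T_*$ is arbitrary and the constants do not depend on it, the solution is global and the estimates hold for all $T$. We choose $\kappa$ so that $C\kappa\le\delta$, and $N\ge2n_*+4$.

*Step 2: the potential.* Lemma 4.2 gives the bound for $U_t$. Sum Lemma 4.3 and Proposition 4.4 over dyadic times. This shows that $\varphi$ and $\mathbf g$ converge at the rate $t^{-2+\delta}$, and that $\varphi_z$ converges at the rate $t^{-3/2+\delta}$.

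The map $(z,v)\mapsto(x,w)$ therefore converges at the rate $t^{-2+\delta}$. Since $\Phi_x=\varphi_z/x_z$ is Lipschitz in $x$, part (i) follows.

*Step 3: scattering.* The frozen quantities converge as $T\to\infty$, and $\Gamma_T-\Gamma_\infty=O(T^{-3/2+\delta})$. By (4.6), $\bar P_\infty=e^p$ for $H\in I_2$. Hence, in the well $U_\infty$, the frequency is $\omega_\infty=e^{-p}$ and $\theta_\infty=\vartheta+e^{-p}\Gamma_\infty$ is an angle variable.

By Lemma 5.3(ii), on $[T/2,T]$,
$$f=g_0^T(\theta_\infty-t\omega_\infty,p)+O(\varepsilon_1T^{-1+\delta}),\qquad\|g_0^T\|_{C^{N/2}}\lesssim\varepsilon_1.$$
Comparing overlapping time intervals shows that $g_0^T$ converges uniformly, at the rate $T^{-1+\delta}$, to some $g_\infty\in C^{n_*}$.

The function $g_\infty(\theta_\infty-t\omega_\infty,p)$ has Lipschitz constant $O(\varepsilon_1t)$. Replacing the coordinates at time $t$ by the limiting ones therefore costs $O(\varepsilon_1t^{-1+\delta})$. This proves (ii).

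Since $\omega_\infty'\ne0$ on the support of $\nabla g_\infty$, the Riemann–Lebesgue lemma gives the weak convergence in (iii). Passing to the limit in (1.2) shows that $F_\infty(E_\infty)$ generates $U_\infty$. Finally, we translate time back and recall that $\varepsilon_1=C_1\varepsilon$. ∎

Corollary 1.2 follows by applying the theorem to $\bar f+f_1\in\mathcal G(C\eta+\varepsilon,r_0)$.
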